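\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{proposition}{section}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\can}{\mathrm{can}}
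\newcommand{\RG}{R\Gamma}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\dlog}{dlog}

\title{On a question of Bass in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bass asked whether $K_n(R)\cong K_n(R[t])$ forces $K_n(R)\cong K_n(R[t_1,t_2])$. We show that the answer is no over every perfect field of positive characteristic, and that no finite number of variables is enough. For each $r\geq 1$ we construct a normal graded domain $S$ with an isolated singularity such that finitely generated projective modules are stably free over $S[t_1,\ldots,t_r]$, but not all of them are over $S[t_1,\ldots,t_{r+1}]$. The mechanism differs from the one in characteristic zero: for cones of dimension less than $p$ which lift modulo $p^2$, we prove that the answer is yes in all degrees $n\leq 0$.
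\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this note is the number of variables needed to detect the failure of homotopy invariance in algebraic $K$-theory. For a ring $R$ and $r\geq 1$, set
\[
N_rK(R):=\fib\bigl(K(R[t_1,\ldots,t_r])\to K(R)\bigr),
\]
so that the homotopy groups of $N_1K(R)$ are Bass' groups $NK_n(R)$. The ring $R$ is called \textbf{$K_n$-regular} if $N_rK_n(R)=0$ for all $r$. In 1972, Bass asked whether the first variable already controls the second \cite[Question $(\mathrm{VI})_n$]{bass}:
\begin{quote}
Does $K_n(R)\cong K_n(R[t])$ imply that $K_n(R)\cong K_n(R[t_1,t_2])$?
\end{quote}
In characteristic zero this was settled by Corti\~nas, Haesemeyer, Walker and Weibel \cite{chww-bass,chww-negative}. The answer is yes for algebras essentially of finite type over a field of infinite transcendence degree, such as $\mathbb{C}$, and it is no, with $n=0$, for a certain normal surface over $\Q$. Shen has since found further examples of both kinds \cite{shen}. All of this work goes through the rational comparison of $K$-theory with cyclic homology. To our knowledge, the question has remained open in characteristic $p$.

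There is a reason for this case to be different. By a theorem of Davis \cite{davis}, a counterexample must have $NK_{n-1}(R)\neq 0$ and $NK_n(R)=0$, so one is looking for a gap in the sequence of $NK$-groups. Over $\Q$, a class in the Hodge cohomology of a resolution contributes to just two adjacent groups, and gaps are to be expected. In characteristic $p$, the same class comes with all of its multiples by the B\"okstedt generator, and these tend to fill every gap. Our main result is that gaps exist nonetheless, and can be as long as we like.

\begin{theorem}\label{thm:main}
Let $k$ be a perfect field of characteristic $p>0$ and let $r\geq 1$. For each $n\leq 0$ there is a normal graded domain $S$ of finite type over $k$, of dimension $r-n+8$ and smooth away from one point, such that
\[
K_n(S)\xrightarrow{\ \cong\ }K_n(S[t_1,\ldots,t_r]),\qquad\text{but}\qquad K_n(S)\to K_n(S[t_1,\ldots,t_{r+1}])\ \text{ is not surjective.}
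\]
When $n=0$, every finitely generated projective $S[t_1,\ldots,t_r]$-module is stably free, and this fails for $S[t_1,\ldots,t_{r+1}]$. For each $n>0$ there is an associative $k$-algebra with the two displayed properties.
\end{theorem}

The case $r=1$ answers Bass' question. In contrast with characteristic zero, $k$ may be an algebraically closed field of any size. We do not know of commutative examples with $n>0$.

The rings in Theorem~\ref{thm:main} are cones over projective varieties polarized by $\Q$-divisors. Our second result makes the heuristic above precise. It shows that, for large $p$, such a cone cannot be a counterexample if it comes from characteristic zero.

\begin{theorem}\label{thm:lift}
Let $S$ be the cone over an admissible pair (Definition~\ref{def:admissible}), and let $U\subset \Spec S$ be the complement of the vertex. Suppose that $\dim S<p$ and that $U$ lifts to $W_2(k)$ together with its $\Gm$-action. If $n\leq 0$ and $NK_n(S)=0$, then $S$ is $K_n$-regular.
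\end{theorem}

\subsection{Methods}
We take our approach from Elmanto and Riggenbach's study of the $p$-adic unit disk \cite{er}. They split $\THH$ of a polynomial extension by weight, note that the cyclotomic Frobenius $\varphi$ multiplies weights by $p$, so that $\varphi-\can$ is triangular, and then feed in the Segal conjecture. (Weight decompositions of this kind go back to Hesselholt--Madsen \cite{hm}; see Speirs \cite{speirs} for a treatment in the language of \cite{ns}.) We apply the same two ingredients to the grading of a cone. In \S\ref{sec:cones}, triangularity gives a filtration of $N_rK(S)$ whose graded pieces are homotopy orbits. The passage from $K$-theory to $\THH$ uses cdh descent, as in the computations for cones in characteristic zero \cite{chww-cones}, and a weight estimate modelled on Teleman's \cite{teleman}.

In \S\ref{sec:segal} we read the Segal conjecture one weight at a time: after inverting the B\"okstedt generator, the weight $w$ part of $\THH$ is governed by the weight $pw$ part of de Rham cohomology. So a gap will appear if we can find a cone which has Hodge cohomology in weight $1$ and no de Rham cohomology in weight $p$. The relation between B\"okstedt torsion and non-degeneration of spectral sequences is due to Mathew \cite{mathew}. In \S\ref{sec:example} we build such a cone from the graph of Frobenius in $\PP^1\times\PP^1$. The use of a purely inseparable multisection is in the spirit of Raynaud's counterexample to Kodaira vanishing \cite{raynaud}. Theorem~\ref{thm:main} is deduced in \S\ref{sec:bass}.

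\subsection{Notation}
Throughout, $k$ is a perfect field of characteristic $p>0$ and $K$-theory is nonconnective. We use cyclotomic spectra as in \cite{ns} and write $\TT$ for the circle group. A spectrum is $m$-connective if its homotopy groups vanish below degree $m$. We also use the following conventions and standard facts.
\begin{enumerate}
\item We write $u\in\pi_2\THH(k)$ for the B\"okstedt generator. For a $k$-algebra $A$ we have $\THH(A)/u\simeq\HH(A)$, where $\HH$ is taken relative to $k$ \cite[Theorem 6.7]{bms}. If $A$ is smooth, then $\pi_*\THH(A)\cong\Omega^*_A[u]$ \cite[Theorem B]{hesselholt-curves}. So for a smooth variety $V$ there is a spectral sequence
\begin{equation}\label{eq:ss}
H^a(V,\Omega^b)\cdot u^i\Longrightarrow \pi_{b-a+2i}\THH(V).
\end{equation}
We call $b-a$ the \textbf{degree} of a class in $H^a(V,\Omega^b)$.
\item Suppose that a $\Gm$-variety $V$ is covered by invariant affine opens; by \cite{sumihiro} this holds if $V$ is normal. Then $\THH(V)=\bigoplus_{w\in\Z}\THH(V)_w$ as $\THH(k)$-modules with $\TT$-action, and $\varphi$ carries $\THH(V)_w$ to $(\THH(V)_{pw})^{tC_p}$. See \cite[\S3 and Appendix A]{ammn}, where the construction is written for $\N$-gradings; it is the same for $\Z$-gradings. A subscript $w$ always denotes the part of weight $w$.
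\end{enumerate}

\section{The $K$-theory of a cone, weight by weight}\label{sec:cones}

In this section we express $N_rK$ of a cone in terms of $\THH$ of the cone and of its smooth locus.

\subsection{Cones and their differential forms}

\begin{definition}\label{def:admissible}
An \textbf{admissible pair} $(W,\Delta)$ consists of a smooth, projective, geometrically connected $k$-variety $W$ of positive dimension and an ample $\Q$-divisor $\Delta=\sum\delta_iD_i$. We require that $\sum D_i$ has simple normal crossings, and that the denominators of the $\delta_i$ are pairwise coprime and prime to $p$. The \textbf{cone} over $(W,\Delta)$ is the graded ring
\[
S=\bigoplus_{w\geq 0}H^0(W,\cO(\fl{w\Delta}))\,s^w.
\]
\end{definition}

By \cite{demazure}, $S$ is a finitely generated normal domain of dimension $\dim W+1$. Put
\[
Y_0=\Spec_W\bigoplus_{w\geq 0}\cO(\fl{w\Delta})s^w,\qquad U=\Spec_W\bigoplus_{w\in\Z}\cO(\fl{w\Delta})s^w .
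\]
The map $Y_0\to\Spec S$ is projective. It contracts the zero section to the vertex and identifies $U$ with the complement of the vertex. Let $f\colon U\to W$ be the projection. For $w\in\Z$ we set
\[
\Omega^b(w):=\Omega^b_W(\log\{w\Delta\})(\fl{w\Delta}),\qquad H^{a,b}(w):=H^a(W,\Omega^b(w)),
\]
where the logarithmic poles are along those $D_i$ with $w\delta_i\notin\Z$. The exterior derivative of rational forms makes $\Omega^\bullet(p)$ into a complex.

\begin{lemma}\label{lem:forms}
The variety $U$ is smooth, and there are exact sequences
\[
0\to\Omega^b(w)\to (f_*\Omega^b_U)_w\to\Omega^{b-1}(w)\to 0 .
\]
For $w=p$ they exhibit $(f_*\Omega^\bullet_U)_p$ as an extension of the complex $\Omega^\bullet(p)[-1]$ by $\Omega^\bullet(p)$.
\end{lemma}

\begin{proof}
The sequence will be given by the contraction $\iota$ with the Euler vector field. The assertions are \'etale local on $W$, so we may replace $W$ by $\A^\nu$ and $\Delta$ by $\sum\delta_i\{z_i=0\}$, where some $\delta_i$ may be zero. Write $\delta_i=h_i/q_i$ in lowest terms and let $\ell_i(m,w)=q_im_i+h_iw$ for $(m,w)\in\Z^\nu\times\Z$. Then $\cO(U)$ is spanned by the monomials $z^ms^w$ with $\ell_i(m,w)\geq 0$ for all $i$. The cokernel of $(\ell_i)_i\colon\Z^{\nu+1}\to\Z^\nu$ is the quotient of $\prod\Z/q_i$ by the element $(h_i)_i$, which is zero by the Chinese remainder theorem. Hence $U\cong\A^\nu\times\Gm$.

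Identify $k^{\nu+1}$ with the span of the $\dlog z_i$ and $\dlog s$. The $b$-forms on $U$ of multidegree $v=(m,w)$ are $z^ms^w\cdot\bigwedge^bL_v$, where $L_v\subset k^{\nu+1}$ is the common kernel of those $\ell_i$ for which $\ell_i(v)=0$. The operator $\iota$ is induced by the last coordinate $L_v\to k$. Since the $q_i$ are units in $k$, this map is surjective, and its kernel is spanned by the $\dlog z_i$ with $\ell_i(v)>0$. Thus $\iota$ is exact and its kernel in weight $w$ is $\Omega^b(w)s^w$. In weight $p$ we have $d\iota+\iota d=0$ and $d(\omega s^p)=(d\omega)s^p$, which gives the last claim.
\end{proof}

\subsection{The defect of descent}
By the local description just given, $Y_0$ is toroidal without self-intersection, the boundary being the zero section together with the preimages of the $D_i$. The cones which correspond to strata of $U$ are regular. We may therefore resolve $Y_0$ by star subdivisions which leave these cones alone (\cite[Chapter II, \S2]{kkms}, \cite[\S10]{kato}). These are normalized blow-ups of monomial ideals, so they are $\Gm$-equivariant. We obtain a smooth quasi-projective $\Gm$-variety $Y$ and an equivariant projective morphism $Y\to\Spec S$ which is an isomorphism over $U$. The reduced fibre over the vertex is a simple normal crossings divisor $E=\bigcup E_i$ with invariant components. Put
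\[
\cF^b:=\Omega^b_Y(\log E)(-E).
\]

\begin{lemma}\label{lem:weights}
Restriction to $U$ identifies $\RG(Y,\cF^b)$ with $\bigoplus_{w>0}\RG(U,\Omega^b)_w$.
\end{lemma}

\begin{proof}
It suffices to show that $\RG(Y,\cF^b)$ has only positive weights and that the local cohomology $\RG_E(Y,\cF^b)$ has only weights $\leq 0$. We may assume that $k$ is algebraically closed.

Since $Y$ is proper over $\Spec S$, every point $y$ has a limit $\lim_{\lambda\to0}\lambda y$, and $\lim_{\lambda\to\infty}\lambda y$ exists exactly when $y\in E$. For a component $P$ of the fixed locus, let $P^+$ and $P^-$ be the sets of points whose limit at $0$, respectively $\infty$, lies in $P$. These are smooth, locally closed, and affine bundles over $P$ \cite{bb,hesselink}, and we have $Y=\coprod P^+$ and $E=\coprod P^-$. Both decompositions come from filtrations by closed subsets, as one sees from an equivariant embedding of $Y$ in a projective space. So it is enough to bound the weights of the local cohomology of $\cF^b$ along $P^+$ from below, and along $P^-$ from above. If $\mathcal N$ is the normal bundle of $P^\pm$, then this local cohomology has an exhaustive filtration whose graded pieces are shifts of
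\[
\RG(P^\pm,\cF^b\otimes\det\mathcal N\otimes\mathrm{Sym}^i\mathcal N),\qquad i\geq 0 .
\]
Functions on $P^+$ have weights $\geq0$, and functions on $P^-$ have weights $\leq 0$. By the graded Nakayama lemma, we only need to bound the weights of the fibres of these bundles along $P$.

At a point of $P$, choose formal coordinates $z_j$ of weights $w_j$ such that $E=\{\prod_{j\in J}z_j=0\}$. The weights of the fibre of $\cF^b$ have the form $\sum_{j\in I}w_j$ with $I\supset J$. The normal bundle of $P^+$ has the weights $-w_j$ with $w_j<0$, and that of $P^-$ has the weights $-w_j$ with $w_j>0$. For $P^-$, all weights are therefore at most $\sum_{j\in I}w_j-\sum_{w_j>0}w_j\leq 0$. For $P^+$, they are at least
\[
\sum_{j\in I}w_j-\sum_{w_j<0}w_j\ \geq\sum_{j\in J,\ w_j>0}w_j .
\]
The last sum is positive: $P^-$ is cut out by the $z_j$ with $w_j>0$ and is contained in $E$, so some $j\in J$ has $w_j>0$.
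\end{proof}

For a nonempty set $I$ of indices, let $E_I=\bigcap_{i\in I}E_i$. For a presheaf of spectra $G$ on $k$-schemes, we put
\[
G(Y,E):=\fib\Bigl(G(Y)\to\lim_IG(E_I)\Bigr),\qquad G(S,S_+):=\fib\bigl(G(S)\to G(k)\bigr).
\]
Our main object is the graded cyclotomic spectrum
\[
X:=\fib\bigl(\THH(S,S_+)\to\THH(Y,E)\bigr).
\]

\begin{lemma}\label{lem:X}
\leavevmode
\begin{enumerate}
\item We have $X_w=0$ for $w\leq 0$, and $X_w\simeq\fib(\THH(S)_w\to\THH(U)_w)$ for $w>0$.
\item The spectrum $X$ is bounded below. For each $m$, all but finitely many $X_w$ are $m$-connective.
\end{enumerate}
\end{lemma}

\begin{proof}
The sheaf $\cF^b$ has the standard resolution $\Omega^b_Y\to\bigoplus_i\Omega^b_{E_i}\to\bigoplus_{i<j}\Omega^b_{E_i\cap E_j}\to\cdots$. So \eqref{eq:ss} has an analogue for $\THH(Y,E)$ with $\cF^b$ in place of $\Omega^b$. By Lemma~\ref{lem:weights}, restriction identifies $\THH(Y,E)$ with $\bigoplus_{w>0}\THH(U)_w$. As $\THH(S,S_+)=\bigoplus_{w>0}\THH(S)_w$, this gives (1).

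The same spectral sequence shows that $\THH(Y,E)$ is bounded below, and that its homotopy groups are finitely generated $S$-modules, since $Y$ is proper over $S$. The homotopy groups of $\THH(S)$ are finitely generated as well \cite{dm}. Since $\THH$ commutes with localization, $X$ vanishes after inverting any homogeneous element of $S_+$. Thus each $\pi_jX$ is finite-dimensional, and (2) follows.
\end{proof}

\subsection{The weight filtration}
Let $B_r=\fib(\THH(\mathbb S[t_1,\ldots,t_r])\to\mathbb S)$. As a spectrum with $\TT$-action,
\begin{equation}\label{eq:B}
B_r\simeq\bigoplus_{0\neq m\in\N^r}\Sigma^\infty_+T_m,\qquad T_m=\prod_{m_i>0}\TT/C_{m_i},
\end{equation}
and its Frobenius multiplies $m$ by $p$; see \cite[\S3.1]{er}. We write $|m|$ for the number of nonzero entries of $m$, so that $T_m$ is a torus of dimension $|m|$.

\begin{proposition}\label{prop:filtration}
There is an equivalence $N_rK(S)\simeq\TC(X\otimes B_r)$. This spectrum has a complete decreasing filtration $\Fil^w$, $w\geq 1$, with
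\[
\Fil^w/\Fil^{w+1}\simeq\Sigma(X_w\otimes B_r)_{h\TT}.
\]
If $X_v$ is $m$-connective for all $v\geq w$, then $\Fil^w$ is $(m+1)$-connective.
\end{proposition}

\begin{proof}
The fibre $K^{\mathrm{inv}}$ of the cyclotomic trace is a truncating invariant, so it satisfies cdh descent \cite[Theorem E]{lt}. We apply this to the abstract blow-up $Y\to\Spec S$ and to the closed cover of $E$ by the $E_i$, after taking the product with $\A^r$. It follows that $N_rK^{\mathrm{inv}}(S,S_+)\to N_rK^{\mathrm{inv}}(Y,E)$ is an equivalence. Since $N_rK$ vanishes on the regular schemes $\Spec k$, $Y$ and $E_I$, we get
\[
N_rK(S)\simeq\fib\bigl(N_r\TC(S,S_+)\to N_r\TC(Y,E)\bigr)\simeq\TC(X\otimes B_r).
\]
The second equivalence holds because $\THH$ is symmetric monoidal. No $p$-completion is needed, because the homotopy groups of $X\otimes B_r$ are killed by $p$.

Set $\Fil^w=\TC(\bigoplus_{v\geq w}X_v\otimes B_r)$. This makes sense because $\varphi$ multiplies weights by $p$. By Lemma~\ref{lem:X}(2), the sum over $v$ is also a product, and this remains true after taking homotopy orbits. So the formula of Nikolaus and Scholze reads
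\[
\Fil^w\simeq\fib\Bigl(\varphi-\can\colon\prod_{v\geq w}(X_v\otimes B_r)^{h\TT}\to\prod_{v\geq w}(X_v\otimes B_r)^{t\TT}\Bigr),
\]
and the filtration is complete. The map $\can$ preserves $v$ and $\varphi$ strictly increases it. Hence the $w$-th graded piece is the fibre of $\can$ on $X_w\otimes B_r$, which is $\Sigma(X_w\otimes B_r)_{h\TT}$. The connectivity of these pieces tends to infinity, and the last claim follows.
\end{proof}

\section{The Segal conjecture in a single weight}\label{sec:segal}

By Proposition~\ref{prop:filtration}, gaps in $N_rK_*(S)$ depend on how $u$ acts on the spectra $\THH(U)_w$. We first explain what survives after inverting $u$, and then treat the liftable case.

\begin{lemma}\label{lem:segal}
For every $w$, the cyclotomic Frobenius induces a Frobenius-semilinear equivalence
\[
\THH(U)_w[u^{-1}]\simeq(\HH(U)_{pw})^{t\TT}.
\]
In particular, if $\RG(U,\Omega^\bullet)_{pw}=0$, then every element of $\pi_*\THH(U)_w$ is killed by a power of $u$.
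\end{lemma}

\begin{proof}
The Segal conjecture for smooth $k$-algebras (\cite[Proposition 6.6]{hesselholt-zeta}, \cite[Corollary 8.18]{bms}) and Zariski descent show that $\varphi\colon\THH(U)[u^{-1}]\to\THH(U)^{tC_p}$ is an equivalence. By \cite[Proposition 6.4 and Theorem 6.7]{bms} we have
\[
\THH(U)^{tC_p}\simeq\THH(U)^{t\TT}/p\simeq\HH(U)^{t\TT}.
\]
These comparison maps are natural for $\THH(k)$-modules with $\TT$-action, so they restrict to equivalences on each summand $\THH(U)_v$. As $\HH(U)$ is bounded, $\HH(U)^{t\TT}$ is the direct sum of the $(\HH(U)_v)^{t\TT}$. Thus $\varphi$ is an equivalence between two direct sums, and it takes the summand with index $w$ into the summand with index $pw$. It is therefore an equivalence between these two summands.

Periodic cyclic homology of a smooth variety has a complete exhaustive filtration whose graded pieces are even shifts of de Rham cohomology \cite{antieau}. Its construction uses only the $\TT$-action and the Postnikov filtration on affine opens, so it applies to each $\HH(U)_v$ separately. This gives the last assertion.
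\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Fix $w\geq 1$ and let $M=\THH(U)_w$. We begin by showing that $\pi_*M$ is free over $k[u]$. Let $h=\sum_{a,b}\dim H^a(U,\Omega^b)_w$, which is finite by Lemma~\ref{lem:forms}. By \eqref{eq:ss}, the $k[u]$-module $\pi_*M$ is finitely generated. Since $\dim U<p$, the formula $x_0\otimes\cdots\otimes x_b\mapsto\frac1{b!}x_0\,dx_1\cdots dx_b$ for $b\leq\dim U$ defines, on each invariant affine open, a graded quasi-isomorphism of mixed complexes from the Hochschild complex to $(\Omega^*,0,d)$. Hence $\pi_*(M/u)$ has dimension $h$. By Lemma~\ref{lem:segal} it also follows that the rank of $\pi_*M$ is the total dimension of $H^*(U,\Omega^\bullet)_{pw}$.

This dimension is again $h$, by the theorem of Deligne and Illusie \cite{di}. Indeed, $\Gm$ is linearly reductive, so on invariant affine opens of the lift of $U$ we can choose lifts of Frobenius which multiply weights by $p$. The resulting decomposition of the de Rham complex matches weight $pw$ with the forms of weight $w$. Now a free summand of $\pi_*M$ contributes $1$ to both the rank and $\dim\pi_*(M/u)$, whereas a cyclic torsion summand contributes $0$ and $2$ respectively. So there is no torsion, and $\pi_*M\cong\bigoplus_{a,b}H^a(U,\Omega^b)_w[u]$.

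The spectrum $\THH(S)_w$ is connective, and $\pi_0\THH(S)_w=S_w=H^0(U,\cO)_w$ injects into $\pi_0M$. By Lemma~\ref{lem:X}(1), we obtain for every $j\leq 0$:
\begin{equation}\label{eq:criterion}
\pi_{j-1}X_w\neq 0\iff H^a(U,\Omega^b)_w\neq0\ \text{ for some $a>0$ and $b$ with } b-a\in\{j,j-2,j-4,\ldots\}.
\end{equation}

Suppose now that $n\leq 0$ and that $S$ is not $K_n$-regular. By Proposition~\ref{prop:filtration}, some $X_w$ is not $n$-connective. We take the largest such $w$ and claim that $\pi_{n-1}X_w\neq0$. By \eqref{eq:criterion}, there is a nonzero group $H^a(U,\Omega^b)_w$ with $a>0$ and degree at most $n$. If its degree is $n$, the claim follows. Otherwise Lemma~\ref{lem:forms} gives a nonzero group $H^{a,b}(w)$ of some degree $j<n$. The connecting maps in that lemma have the form $H^{a,b}(w)\to H^{a+1,b+1}(w)$. Among the nonzero groups of degree $j$, the one with the smallest $a$ therefore injects into $H^a(U,\Omega^b)_w$, and the one with the largest $a$ is a quotient of $H^a(U,\Omega^{b+1})_w$. Thus $U$ has classes of weight $w$ and with $a>0$ in both degrees $j$ and $j+1$. One of these degrees has the parity of $n$, so \eqref{eq:criterion} proves the claim.

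Finally, take $r=1$. Projection to the summand $m=1$ of \eqref{eq:B} is a map of cyclotomic spectra $B_1\to\Sigma^\infty_+\TT$, where the target has zero Frobenius. It gives a map
\[
N_1K(S)\to\Sigma(X\otimes\Sigma^\infty_+\TT)_{h\TT}=\Sigma X\to\Sigma X_w .
\]
The restriction of this map to $\Fil^w$ factors through the split surjection $\Fil^w/\Fil^{w+1}\to\Sigma X_w$. By the choice of $w$, the spectrum $\Fil^{w+1}$ is $(n+1)$-connective. Hence $NK_n(S)$ surjects onto $\pi_{n-1}X_w\neq0$.
\end{proof}

\section{A cone whose $\THH$ is bounded in weight one}\label{sec:example}

We now construct the rings of Theorem~\ref{thm:main}. There are three steps.
\begin{enumerate}
\item In Proposition~\ref{prop:surface} we find a surface with Hodge cohomology in weight $1$ and no de Rham cohomology in weight $p$.
\item In Lemma~\ref{lem:lines} we find two polarizations of $\PP^1$. One of them lowers degrees in weight $1$ only, and the other raises degrees in all small weights.
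\item In Theorem~\ref{thm:cone} we take a product, so that only weight $1$ is left in negative degrees.
\end{enumerate}
We will use that rational numbers whose denominator is a prime outside a given finite set are dense. All of our conditions on coefficients are open. So we may, and do, choose the denominators of all coefficients, on all factors, to be distinct primes different from $p$.

\subsection{The graph of Frobenius}
We need the following invariance property of logarithmic forms.

\begin{lemma}\label{lem:blowup}
Let $D$ be a simple normal crossings divisor on a smooth surface, and let $\Theta$ be a $\Q$-divisor supported on $D$. Let $\pi$ be the blow-up at a $k$-point of $D$ and put $D'=\pi^{-1}(D)_{\mathrm{red}}$. Then pullback is an equivalence
\[
\Omega^b(\log D)(\fl\Theta)\xrightarrow{\ \simeq\ }R\pi_*\bigl(\Omega^b(\log D')(\fl{\pi^*\Theta})\bigr).
\]
\end{lemma}

\begin{proof}
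Let $C$ be the exceptional curve, and recall that $R\pi_*\cO=R\pi_*\cO(C)=\cO$. If the centre is a node of $D$, then $\Omega^b(\log D')=\pi^*\Omega^b(\log D)$ and $\fl{\pi^*\Theta}-\pi^*\fl\Theta$ is $0$ or $C$. We conclude by the projection formula. If the centre is a smooth point of $D$, then $\fl{\pi^*\Theta}=\pi^*\fl\Theta$, so we may take $\Theta=0$. For $b=1,2$, a computation in the two standard charts shows that the injection $\pi^*\Omega^b(\log D)\to\Omega^b(\log D')$ has cokernel $\cO_C(-1)$, which is acyclic.
\end{proof}

\begin{proposition}\label{prop:surface}
There is an admissible pair $(W_0,\Delta_0)$, with $W_0$ a rational surface, such that
\begin{enumerate}
\item $H^{2,0}(1)\cong H^{0,1}(1)\cong k$, and all other groups $H^{a,b}(1)$ vanish;
\item $\RG(W_0,\Omega^\bullet(p))=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The pair.} On $\PP^1$, let $Z=[0]+[1]+[\infty]$ and
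\[
\theta=\tfrac1{p+1}\bigl([0]+[1]-2[\infty]\bigr).
\]
Then $\deg\theta=0$, $\deg\fl\theta=-1$ and $\deg\fl{p\theta}=-2$. Let $F\colon\PP^1\to\PP^1$ be the $k$-morphism $x\mapsto x^p$, so that $F^*\theta=p\theta$. In $\PP^1\times\PP^1$, with coordinates $(x,y)$, consider the graph $\{y=x^p\}$ of $F$ and the ample divisor
\[
\{y=0\}+\{y=1\}+\{y=\infty\}+\{x=\infty\}.
\]
They meet at $(0,0)$, $(1,1)$ and $(\infty,\infty)$. Blow up $k$-points over these three points until the reduced preimage $D=\sum D_i$ of the divisor and the strict transform $\Gamma$ of the graph together have simple normal crossings. Call the resulting surface $W_0$, and let $g\colon W_0\to\PP^1$ be the map given by $y$. The coordinate $x$ identifies $\Gamma$ with $\PP^1$, the divisor $D|_\Gamma$ with $Z$, and $g|_\Gamma$ with $F$.

A large multiple of the pullback of our ample divisor, minus a suitable exceptional divisor, is an ample divisor supported on $D$ in which every $D_i$ has positive coefficient. As $g^*\theta$ is numerically trivial, we can choose arbitrarily small positive rational numbers $\epsilon_i$ and $\epsilon$ such that
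\[
\Delta_0=g^*\theta+\sum\epsilon_iD_i-\epsilon\Gamma
\]
is ample. We take them so small that $\fl{w\Delta_0}=\fl{wg^*\theta}-\Gamma$ for $w=1$ and $w=p$. By our convention on denominators, $(W_0,\Delta_0)$ is admissible, and $\{w\Delta_0\}$ has support $D+\Gamma$ for these two values of $w$.

\emph{Reduction to $\PP^1$.} For $w=1,p$ there is an exact sequence
\[
0\to\Omega^b(w)\to\Omega^b_{W_0}(\log D)(\fl{wg^*\theta})\to\Omega^b_\Gamma(\log Z)(\fl{wp\theta})\to0 .
\]
Here we have used that $\Gamma$ is transversal to $D$, so that rounding down commutes with restriction to $\Gamma$. By Lemma~\ref{lem:blowup}, the cohomology of the middle term can be computed on $\PP^1\times\PP^1$. Since $\RG(\PP^1,\cO)=k$ and $\RG(\PP^1,\Omega^1(\log\infty))=0$, the K\"unneth formula shows that it is pulled back from $\PP^1$ along $g$. Thus
\begin{equation}\label{eq:fibre}
\RG(W_0,\Omega^b(w))\simeq\fib\Bigl(F^*\colon\RG\bigl(\PP^1,\Omega^b(\log Z)(\fl{w\theta})\bigr)\to\RG\bigl(\PP^1,\Omega^b(\log Z)(\fl{wp\theta})\bigr)\Bigr).
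\end{equation}
For $w=p$ all of the maps involved commute with the exterior derivative, so \eqref{eq:fibre} also holds with $\Omega^\bullet$ in place of $\Omega^b$.

\emph{Weight $1$.} We have $\Omega^1(\log Z)\cong\cO(1)$. For $b=0$, the two line bundles in \eqref{eq:fibre} are $\cO(-1)$ and $\cO(-2)$, so the fibre is $k[-2]$. For $b=1$ they are $\cO$ and $\cO(-1)$, so the fibre is $k$. For $b=2$ both terms vanish. This proves (1).

\emph{Weight $p$.} The map $F^*$ kills $1$-forms, so it factors as
\[
\Omega^\bullet(\log Z)(\fl{p\theta})\longrightarrow\cO(\fl{p\theta})\longrightarrow F_*\bigl(\Omega^\bullet(\log Z)(\fl{p^2\theta})\bigr).
\]
The kernel of the first map is $\Omega^1(\log Z)(\fl{p\theta})[-1]$. At a point where $\theta$ has coefficient $\tau$, the complex on the right is spanned by $z^m$ and $z^m\dlog z$ with $m\geq-p^2\tau$, and its cohomology is spanned by those terms with $p\mid m$. So, by the Cartier isomorphism, the second map is an isomorphism onto $\mathcal H^0$, and $\mathcal H^1\cong\Omega^1(\log Z)(\fl{p\theta})$. This line bundle is $\cO(-1)$, which is acyclic. Hence both maps are equivalences on $\RG$, which proves (2).
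\end{proof}

\subsection{Moving the degrees}

\begin{lemma}\label{lem:lines}
Let $N\geq 1$. There are admissible pairs $(\PP^1,\Delta_-)$ and $(\PP^1,\Delta_+)$ with the following properties.
\begin{enumerate}
\item For $\Delta_-$, the only nonzero group $H^{a,b}(1)$ is $H^{1,0}(1)\cong k$, and $H^{1,b}(w)=0$ for all $w\geq 2$.
\item For $\Delta_+$ and $1\leq w\leq N$, the only nonzero group $H^{a,b}(w)$ is $H^{0,1}(w)\cong k$. Moreover $H^{1,b}(w)=0$ for all $w\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For an ample $\Delta$ on $\PP^1$ and $w\geq1$, the line bundle $\Omega^1(w)=\Omega^1_{\PP^1}(\lceil w\Delta\rceil)$ has degree at least $-1$. So $H^{1,1}(w)$ always vanishes.

Let $\Delta_-=\alpha_0[0]+\alpha_1[1]+(\alpha_\infty-2)[\infty]$ with $\frac9{10}<\alpha_i<1$. Then $\Omega^0(1)\cong\cO(-2)$ and $\Omega^1(1)\cong\cO(-1)$. For $w\geq 2$ we have $\deg\fl{w\Delta_-}>\frac7{10}w-3>-2$.

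Let $\Delta_+=\eta_0[0]+\eta_1[1]-\eta_\infty[\infty]$ with $0<\eta_i<1/N$ and $\eta_\infty<\eta_0$. For $1\leq w\leq N$ we have $\Omega^0(w)\cong\cO(-1)$ and $\Omega^1(w)\cong\cO$. For all $w\geq1$ we have $\deg\fl{w\Delta_+}\geq\fl{w\eta_0}+\fl{-w\eta_\infty}\geq-1$.
\end{proof}

\begin{theorem}\label{thm:cone}
For each $c\geq1$ there is an admissible pair $(W,\Delta)$ with $\dim W=c+5$ whose cone has the following properties.
\begin{enumerate}
\item The spectrum $X_w$ is connective for all $w\geq 2$.
\item We have $X_1\simeq\Sigma^{-1}M$, where $M=\THH(U)_1$. The group $\pi_jM$ is $k$ for $j=1-c$ and $j=2-c$, and is zero otherwise.
\end{enumerate}
\end{theorem}

\begin{proof}
On $W_0$, the sheaves $\Omega^b(w)$ are twists of finitely many vector bundles by powers of an ample line bundle. By Serre vanishing there is an $N\geq1$ such that they have no higher cohomology for $w>N$. Apply Lemma~\ref{lem:lines} with this $N$ and set
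\[
(W,\Delta)=(W_0,\Delta_0)\times(\PP^1,\Delta_+)^3\times(\PP^1,\Delta_-)^c .
\]
Here $\Delta$ is the sum of the pullbacks of the divisors on the factors, and the coefficients vary slightly from copy to copy so as to have distinct denominators. The groups $H^{a,b}(w)$, and the cohomology of the complex $\Omega^\bullet(p)$, are computed by the K\"unneth formula.

Suppose that $2\leq w\leq N$. The classes on $W_0$ have degree at least $-2$, those on each $(\PP^1,\Delta_+)$ have degree $1$, and those on each $(\PP^1,\Delta_-)$ have degree at least $0$. So all classes in $H^{*,*}(w)$ have degree at least $1$. By Lemma~\ref{lem:forms} and \eqref{eq:ss}, $\THH(U)_w$ is $1$-connective, and so $X_w$ is connective. Suppose next that $w>N$. Then no factor has higher cohomology. Hence $\THH(U)_w$ is connective and $\pi_0\THH(U)_w=S_w=\pi_0\THH(S)_w$, so that $X_w$ is again connective. This proves (1).

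For $w=1$, the nonzero groups are $H^{c+2,3}(1)\cong H^{c,4}(1)\cong k$. In particular $S_1=0$, so $\THH(S)_1=0$ and $X_1\simeq\Sigma^{-1}M$. By Lemma~\ref{lem:forms}, the group $H^a(U,\Omega^b)_1$ is $k$ for
\[
(a,b)=(c+2,3),\ (c+2,4),\ (c,4),\ (c,5),
\]
and is zero otherwise. The differentials in the Hochschild--Kostant--Rosenberg spectral sequence increase $a$ and lower the degree by one, so they all vanish. Putting $e=1-c$, we find that $\pi_j(M/u)$ is $k$ for $j=e,e+1,e+3,e+4$, and is zero otherwise.

By Proposition~\ref{prop:surface}(2) we have $\RG(W,\Omega^\bullet(p))=0$. Hence $\RG(U,\Omega^\bullet)_p=0$ by Lemma~\ref{lem:forms}, and $\pi_*M$ is $u$-power torsion by Lemma~\ref{lem:segal}. If $\pi_jM\neq0$, there is thus a nonzero class of degree at least $j$ which is killed by $u$. It gives a nonzero class in $\pi_*(M/u)$ of degree at least $j+3$, and so $j\leq e+1$. Also $M$ is $e$-connective, by \eqref{eq:ss}. It follows that $\pi_jM\cong\pi_j(M/u)$ for $j=e,e+1$, which proves (2).
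\end{proof}

\section{Application: Bass' question}\label{sec:bass}

It remains to translate Theorem~\ref{thm:cone} into $K$-theory. In fact we can compute all of the groups $N_rK_n(S)$ with $n\leq 0$.

\begin{theorem}\label{thm:computation}
Let $c\geq 1$ and let $S$ be the cone of Theorem~\ref{thm:cone}. For all $r\geq1$ and $n\leq0$ there is an isomorphism of abelian groups
\[
N_rK_n(S)\cong\bigoplus_{0\neq m\in\N^r}k^{\binom{|m|}{n+c-1}}.
\]
In particular, $N_rK_n(S)\neq0$ if and only if $1-c\leq n\leq 1-c+r$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:filtration} and Theorem~\ref{thm:cone}(1), the spectrum $\Fil^2$ is $1$-connective. So for $n\leq 0$ we have
\[
N_rK_n(S)\cong\pi_n(M\otimes B_r)_{h\TT}=\bigoplus_{0\neq m\in\N^r}\pi_n(M\otimes\Sigma^\infty_+T_m)_{h\TT}.
\]

Put $e=1-c$. We first show that $M_{h\TT}\simeq k[e]$. The action of $\Gm$ on $U$ induces a $\TT$-equivariant map $\THH(U)\to\THH(U)\otimes\THH(\mathbb S[\lambda^{\pm1}])$, which is split by setting $\lambda=1$. The weight one part of $\THH(\mathbb S[\lambda^{\pm1}])$ is $\Sigma^\infty_+\TT$, so $M$ is an equivariant retract of $M\otimes\Sigma^\infty_+\TT$. Hence $M_{h\TT}$ is a retract of $M$, and its homotopy lies in degrees $e$ and $e+1$. Now consider the Gysin sequence $M\to M_{h\TT}\to\Sigma^2M_{h\TT}$. It shows that $\pi_eM_{h\TT}\cong k$, and that $\pi_{e+1}M_{h\TT}$ injects into $\pi_{e+2}M=0$.

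There is a $\TT$-equivariant ring map $\Z\to\THH(\mathbb F_p)$, where $\Z$ has the trivial action \cite[\S IV.4]{ns}. So we may write $M\otimes\Sigma^\infty_+T_m=M\otimes_\Z C_*(T_m)$. The Postnikov filtration of $C_*(T_m)$ has graded pieces $H_i(T_m)[i]$, each with trivial action. It induces a finite filtration of $(M\otimes\Sigma^\infty_+T_m)_{h\TT}$ whose $i$-th graded piece is
\[
M_{h\TT}\otimes_\Z H_i(T_m)[i]\simeq k^{\binom{|m|}{i}}[e+i].
\]
This piece is concentrated in degree $e+i$. So the filtration is, up to a shift, the Postnikov filtration, and the formula follows.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n\leq0$ and take $S$ as in Theorem~\ref{thm:cone} with $c=r+2-n$. It is a normal graded domain of dimension $c+6=r-n+8$, and it is smooth away from the vertex by Lemma~\ref{lem:forms}. Since $n=1-c+(r+1)$, Theorem~\ref{thm:computation} gives $N_rK_n(S)=0$ and $N_{r+1}K_n(S)\neq0$.

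Suppose that $n=0$. Then $NK_0(S)=0$, so the evaluations $K_0(S[t])\to K_0(S)$ at $t=0$ and $t=1$ agree. We compose them with the map $S\to S[t]$ which sends $x\in S_w$ to $xt^w$. This shows that the identity of $K_0(S)$ factors through $K_0(k)=\Z$. Hence $K_0(S[t_1,\ldots,t_r])=\Z$ and $K_0(S[t_1,\ldots,t_{r+1}])\neq\Z$, which is the assertion about projective modules.

Finally, there is a ring $\Lambda$, Karoubi's suspension of $\Z$, with natural isomorphisms $K_{j+1}(\Lambda\otimes_\Z R)\cong K_j(R)$ for all rings $R$ and all $j$ \cite{cortinas}. Tensoring with $\Lambda$ commutes with adjoining polynomial variables. So if $S$ is the example in degree $0$ and $n>0$, then the $k$-algebra $\Lambda^{\otimes n}\otimes_\Z S$ is an example in degree $n$.
\end{proof}

\begin{remark}\label{rem:needed}
The surface $W_0$ is what makes the argument work. Consider the cone $S'$ over $(\PP^1,\Delta_-)^c$ alone, with $c\geq1$ and $p>c+1$. Its only higher Hodge cohomology in positive weight is in weight $1$, in degrees $-c$ and $1-c$. It is therefore the obvious candidate for a counterexample. But $S'$ satisfies the hypotheses of Theorem~\ref{thm:lift}, and the proof of that theorem shows that $NK_n(S')\neq0$ for all $-c\leq n\leq0$. For the cone of Theorem~\ref{thm:cone}, the $u$-multiples of the two lowest classes are killed in \eqref{eq:ss} by the $u$-multiples of the other two classes, and this opens the gap.
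\end{remark}

\begin{thebibliography}{99}

\bibitem{antieau} B.~Antieau, \emph{Periodic cyclic homology and derived de Rham cohomology}, Ann. K-Theory \textbf{4} (2019).

\bibitem{ammn} B.~Antieau, A.~Mathew, M.~Morrow and T.~Nikolaus, \emph{On the Beilinson fiber square}, Duke Math. J. \textbf{171} (2022).

\bibitem{bass} H.~Bass, \emph{Some problems in ``classical'' algebraic $K$-theory}, in: Algebraic $K$-theory II, Lecture Notes in Math. \textbf{342}, Springer, 1973.

\bibitem{bms} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{129} (2019).

\bibitem{bb} A.~Bia{\l}ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. \textbf{98} (1973).

\bibitem{cortinas} G.~Corti\~nas, \emph{Algebraic v.\ topological $K$-theory: a friendly match}, in: Topics in algebraic and topological $K$-theory, Lecture Notes in Math. \textbf{2008}, Springer, 2011.

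\bibitem{chww-bass} G.~Corti\~nas, C.~Haesemeyer, M.~E.~Walker and C.~Weibel, \emph{Bass' $NK$ groups and cdh-fibrant Hochschild homology}, Invent. Math. \textbf{181} (2010).

\bibitem{chww-negative} G.~Corti\~nas, C.~Haesemeyer, M.~E.~Walker and C.~Weibel, \emph{A negative answer to a question of Bass}, Proc. Amer. Math. Soc. \textbf{139} (2011).

\bibitem{chww-cones} G.~Corti\~nas, C.~Haesemeyer, M.~E.~Walker and C.~Weibel, \emph{$K$-theory of cones of smooth varieties}, J. Algebraic Geom. \textbf{22} (2013).

\bibitem{davis} J.~F.~Davis, \emph{Some remarks on Nil groups in algebraic $K$-theory}, arXiv:0803.1641.

\bibitem{di} P.~Deligne and L.~Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. \textbf{89} (1987).

\bibitem{demazure} M.~Demazure, \emph{Anneaux gradu\'es normaux}, in: Introduction \`a la th\'eorie des singularit\'es II, Travaux en Cours \textbf{37}, Hermann, 1988.

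\bibitem{dm} B.~I.~Dundas and M.~Morrow, \emph{Finite generation and continuity of topological Hochschild and cyclic homology}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{50} (2017).

\bibitem{er} E.~Elmanto and N.~Riggenbach, \emph{On the $K$-theory of the $p$-adic unit disk}, arXiv preprint, October 2024.

\bibitem{hesselholt-curves} L.~Hesselholt, \emph{On the $p$-typical curves in Quillen's $K$-theory}, Acta Math. \textbf{177} (1996).

\bibitem{hesselholt-zeta} L.~Hesselholt, \emph{Topological Hochschild homology and the Hasse--Weil zeta function}, in: An alpine bouquet of algebraic topology, Contemp. Math. \textbf{708}, 2018.

\bibitem{hm} L.~Hesselholt and I.~Madsen, \emph{Cyclic polytopes and $K$-theory of truncated polynomial algebras}, Invent. Math. \textbf{130} (1997).

\bibitem{hesselink} W.~H.~Hesselink, \emph{Concentration under actions of algebraic groups}, in: S\'eminaire d'alg\`ebre Paul Dubreil et Marie-Paule Malliavin, Lecture Notes in Math. \textbf{867}, Springer, 1981.

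\bibitem{kato} K.~Kato, \emph{Toric singularities}, Amer. J. Math. \textbf{116} (1994).

\bibitem{kkms} G.~Kempf, F.~Knudsen, D.~Mumford and B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. \textbf{339}, Springer, 1973.

\bibitem{lt} M.~Land and G.~Tamme, \emph{On the $K$-theory of pullbacks}, Ann. of Math. \textbf{190} (2019).

\bibitem{mathew} A.~Mathew, \emph{Kaledin's degeneration theorem and topological Hochschild homology}, Geom. Topol. \textbf{24} (2020).

\bibitem{ns} T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}, Acta Math. \textbf{221} (2018).

\bibitem{raynaud} M.~Raynaud, \emph{Contre-exemple au ``vanishing theorem'' en caract\'eristique $p>0$}, in: C.~P.~Ramanujam, a tribute, Tata Inst. Fund. Res. Studies in Math. \textbf{8}, Springer, 1978.

\bibitem{shen} W.~Shen, \emph{On higher Du Bois singularities and $K$-regularity}, arXiv:2504.12402.

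\bibitem{speirs} M.~Speirs, \emph{On the $K$-theory of truncated polynomial algebras, revisited}, Adv. Math. \textbf{366} (2020).

\bibitem{sumihiro} H.~Sumihiro, \emph{Equivariant completion}, J. Math. Kyoto Univ. \textbf{14} (1974).

\bibitem{teleman} C.~Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. \textbf{152} (2000).

\end{thebibliography}

\end{document}
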